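\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand\RR{\mathbb{R}}
\newcommand\ep{\epsilon}
\newcommand\pa{\partial}
\newcommand\WF{\mathrm{WF}}
\newcommand\Op{\operatorname{Op}}
\newcommand\Dom{\operatorname{Dom}}
\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\newcommand\codim{\operatorname{codim}}
\newcommand\Span{\operatorname{span}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\sH{\mathsf{H}}
\newcommand\sfc{\mathsf{c}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[The strength of diffracted waves at corners]
{The strength of diffracted waves at corners of arbitrary codimension}
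\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that diffracted waves are weaker than geometric ones for the wave
equation on differential forms, with natural boundary conditions, on
curvilinear polyhedra which need not be convex. This includes Maxwell's
equations, and the Dirichlet and Neumann problems on manifolds with corners.
For almost every pole and for all times, the fundamental solution gains
$(j-1)/2-0$ derivatives at the points of phase space which can only be
reached by diffraction at a corner of codimension at least $j$. Glancing rays
and any number of diffractions are allowed. This establishes the hierarchy of
partially diffractive rays conjectured by Melrose, Vasy and Wunsch for all
poles outside a null set, and for the Schwartz kernel of the wave group
without exception.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed $C^\infty$ Riemannian manifold of dimension $n\geq2$.
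By a \emph{polyhedral cone} we mean a finite union of closed convex polyhedral
cones in $\RR^n$. A \emph{curvilinear polyhedron} is the closure $X$ of a
Lipschitz domain $X^\circ\subset M$ such that each point of $X$ is the center
of a $C^\infty$ chart in which $X$ coincides near $0$ with a polyhedral cone.
Compact manifolds with corners are examples, and so is the complement of an
open cube in a torus.

Each $z\in X$ has a tangent cone $K_z\subset T_zM$. Let $L_z$ be the largest
subspace such that $K_z+L_z=K_z$. The points where $L_z$ has codimension $k$
form a submanifold with tangent spaces $L_z$. Its components are the
\emph{faces} of codimension $k$, the interior having codimension $0$. We write
$X_j$ for the union of the faces of codimension $\geq j$, and $X_j(\rho)$ for
its $\rho$-neighborhood in $X$. In particular $X_{n+1}=\emptyset$.

Let $d$ be the $L^2$ closure of the exterior derivative on
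$C_c^\infty(X^\circ;\Lambda M)$ and let $d^*$ be its adjoint. Then
$\Delta=(d+d^*)^2$ is the Hodge Laplacian with relative boundary conditions.
On functions it is the Dirichlet Laplacian. For $n=3$, in degrees one and two,
it governs Maxwell's equations with a perfectly conducting boundary. The Hodge
star carries our results over to absolute boundary conditions, and so to the
Neumann problem. We study the fundamental solution with pole $o\in X^\circ$,
$$
u_o(t)=\frac{\sin t\sqrt\Delta}{\sqrt\Delta}\,\delta_o,
$$
which lies in $H^{1-n/2-0}_{\mathrm{loc}}(\RR\times X^\circ)$.

We first describe the curves which carry its singularities. Let $\Sigma$ be
the unit cosphere bundle of $M$ over $X$. For $(z,\zeta)\in\Sigma$ let
$\pi(z,\zeta)=(z,\eta)$, where $\eta=\zeta|_{L_z}$, and let
$\dot\Sigma=\pi(\Sigma)$ be the compressed characteristic set. A point of
$\dot\Sigma$ is \emph{hyperbolic} if $|\eta|<1$ and \emph{glancing} if
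$|\eta|=1$. Glancing points, which include all points over $X^\circ$, have a
single preimage. A function is \emph{admissible} if it is a smooth function of
$t$, $z$ and finitely many quantities $\zeta(V)$, with $V$ a smooth vector
field tangent to all faces. These functions descend to $\RR\times\dot\Sigma$
and define its topology. Let $\sH$ be the sum of $\pa_t$ and the geodesic
vector field.

\begin{Def}[Lebeau \cite{Lebeau}]\label{def:ray}
A generalized broken bicharacteristic, or \emph{ray}, is a continuous map
$\gamma$ from an interval to $\dot\Sigma$ with the following properties.
\begin{enumerate}
\item If $\gamma(t_0)$ is glancing, with preimage $\alpha$, then every
admissible $f$ has derivative $\sH f(t_0,\alpha)$ along $\gamma$ at $t_0$.
\item If $\gamma(t_0)$ is hyperbolic and lies over the face $F$, then
$\gamma(t)$ does not lie over $F$ for small $|t-t_0|>0$.
\end{enumerate}
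\end{Def}

As we show in Section~\ref{sec:idea}, at a hyperbolic point a ray has an
incoming velocity $\omega_-$ and an outgoing velocity $\omega_+$. Their
components along the face agree. Definition~\ref{def:ray} imposes no other
relation between them, so a ray which strikes a corner has a whole cone of
continuations. We single out those which can be imitated by a ray that misses
the corner.

\begin{Def}\label{def:geom}
Let $2\leq j\leq n+1$. A ray is \emph{$j$-geometric} if the following holds
at each interior time at which it is hyperbolic over a point $z\in X_j$. In
the cone $K_z$, with the constant metric $g(z)$, there is a $j$-geometric ray,
defined on $\RR$, which does not meet $L_z$ and has velocity $\omega_\pm$ for
$\pm t\gg0$. We call it a \emph{connecting ray}.
\end{Def}

This is a recursion on the codimension, because a connecting ray only meets
faces of smaller codimension than $L_z$. The classes increase with $j$, and
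every ray is $(n+1)$-geometric. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a curvilinear polyhedron, $2\leq j\leq n$ and $0\leq s<(j-1)/2$.
For all poles $o\in X^\circ$ outside a set of Hausdorff dimension at most
$n-(j-1)+2s$ the following holds. If $t>0$, $z\in X^\circ$ and
$$
(t,z,\tau,\zeta)\in\WF^{\,1-n/2+s}(u_o),
$$
then there is a $j$-geometric ray on $[0,t]$ which starts over $o$ and ends at
$(z,-\zeta/\tau)$.

In particular, for almost every pole and every $j$, the fundamental solution
is $(j-1)/2-0$ derivatives smoother away from the $j$-geometric rays.
\end{thm}

The theorem follows from an estimate, valid for all initial data in the
interior, which bounds the diffracted wave by the size of the solution near
the corners. We identify conic subsets of $T^*X^\circ\setminus0$ with subsets
of $\Sigma$.

\begin{thm}\label{thm:estimate}
Let $2\leq j\leq n+1$, let $I\subset(0,\infty)$ be a compact interval, and let
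$A,B$ be pseudodifferential operators of order $0$ with kernels compactly
supported in $X^\circ\times X^\circ$. Suppose that no $j$-geometric ray with
duration in $I$ leads from $\WF'(A)$ to $\WF'(B)$. For
$\Psi\in C_c^\infty((0,\infty))$ put
$u_h(t)=e^{-it\sqrt\Delta}\Psi(h\sqrt\Delta)Af$. Then for every $\ep\in(0,1)$
and $N$ there is $C$ such that, for all $f$ and small $h$,
\begin{equation}\label{eq:estimate}
\|Bu_h\|_{L^2(I\times X)}\leq
Ch^{-1/2}\|\langle t\rangle^{-1}u_h\|_{L^2(\RR\times X_j(h^{1-\ep}))}
+Ch^N\|f\|_{H^{-N}(M)}.
\end{equation}
\end{thm}

For $j=n+1$ the first term on the right is absent, and the theorem says that
singularities travel along rays. For $j\leq n$ it also gives a version of
Theorem~\ref{thm:main} with no exceptional set. Recall that the kernel of
$e^{-it\sqrt\Delta}$ has overall regularity $H^{-n/2-0}$.

\begin{cor}\label{cor:kernel}
Under the hypotheses of Theorem~\ref{thm:estimate}, the Schwartz kernel of
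$Be^{-it\sqrt\Delta}A$ lies in $H^{-n/2+s}(I\times X^\circ\times X^\circ)$ for
every $s<(j-1)/2$.
\end{cor}

Keller's geometric theory of diffraction \cite{Keller} predicts both the
location and the strength of diffracted waves. For the scalar equation, the
location of singularities was determined by Melrose and Sj\"ostrand \cite{MS}
for smooth boundaries. At corners it is due to Lebeau \cite{Lebeau} in the
analytic category and to Vasy \cite{Vasy:corners} in the smooth one. Vasy
\cite{Vasy:forms} then treated differential forms on Lorentzian manifolds with
corners. That work takes place in $H^1$, which no longer contains the form
domain of $\Delta$ when there are reentrant edges \cite{CD}.

The strength is known explicitly for wedges and product cones \cite{CT}, and
the exponent in Theorem~\ref{thm:main} agrees with these formulas. The gain
was proved by G\'erard and Lebeau \cite{GL} for analytic corners in the plane,
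by Melrose and Wunsch \cite{MW} for conic points, and by Melrose, Vasy and
Wunsch \cite{MVW:edge} for edge manifolds. See \cite{FW,Hintz} for later work
on cones. The closest earlier result is \cite[Theorem~1.1]{MVW:corners}. It
concerns the scalar equation on a manifold with corners, with a pole which is
close to a corner of codimension $k$ and is joined to it by geodesics
transversal to the boundary. It gives a gain of $(k-1)/2-0$ derivatives along
the non-glancing diffractive rays leaving that corner. The rays counted as
geometric there are those whose incoming and outgoing directions are joined by
a broken geodesic of length $\pi$ in the link of the corner. Our connecting
rays project to such geodesics, and this notion corresponds to $j=k$.

In \cite[Section~1.1]{MVW:corners} the authors conjecture a stronger theorem,
in which the corners of the link are blown up in turn and the rays are
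stratified by their degree of diffraction. At a corner of codimension three
they predict a gain of half a derivative along the \emph{partially
diffractive} rays, which are limits of rays diffracted by an adjacent edge.
Definition~\ref{def:geom} expresses this iterated construction, the partially
diffractive rays being those which are $3$-geometric but not $2$-geometric.
Thus Theorem~\ref{thm:main} proves the conjectured gain for almost every pole.
It does so in every codimension and for all times, allows glancing, and covers
forms and reentrant corners.

We do not prove the conjecture for each individual pole. For a given pole,
Theorem~\ref{thm:estimate} reduces it to a bound on the mass near $X_j$, which
we verify only off the exceptional set. In a theorem valid for all times some
exceptions are to be expected: a curved mirror can focus the wave on a corner,
and focusing waves gain nothing \cite[Section~1.2]{MVW:corners}. We also do
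not add up the gains from successive diffractions, and our rays, like
Lebeau's, may glide along any face.

The paper is organized as follows. Section~\ref{sec:idea} treats the geometry
of rays and outlines the argument. Sections~\ref{sec:comm}
and~\ref{sec:elliptic} contain the commutator calculation and the elliptic
estimates, which are combined in Section~\ref{sec:barrier}.
Sections~\ref{sec:normal} and~\ref{sec:tangential} prove propagation at
hyperbolic and at glancing points. The results stated above are deduced in
Section~\ref{sec:final}.

\section{Setup and idea of the proof}\label{sec:idea}

In a chart in which $X$ is a cone $K$, each face $F$ is open in its span, and
the tangent cone $K_F$ is the same at all points of $F$. Near a point of $F$
all other faces have smaller codimension. For closed convex polyhedral cones
$P,P'$ and $z\in P'$ one has $\dist(z,P\cap P')\leq C\dist(z,P)$. Consequently
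\begin{equation}\label{eq:poly}
K=K_F\ \text{ in the ball of radius }c\dist(z,\overline F\setminus F)
\text{ about }z\in F.
\end{equation}

\emph{Adapted coordinates} at a point of $F$ are coordinates $z=(x,y)$
centered there in which $X$ is a cone $K$, $F=\{x=0\}$, and $g(0)$ is the
Euclidean metric $g_0$. We write $\zeta=(\xi,\eta)$, $\hat x=x/|x|$ and
$\sigma=x\cdot\xi$. The functions $Y=(z,\eta)$ and $\sigma$ are admissible, and
\begin{equation}\label{eq:virial}
\sH\sigma=1-|\eta|^2+O(|z|)\quad\text{on }\Sigma.
\end{equation}
Points of $\dot\Sigma$ converge to a point over $F$ as soon as their
coordinates $Y$ do. Below, metrics converge in $C^\infty_{\mathrm{loc}}$, and
rays converge if all admissible functions converge locally uniformly along
them.

\begin{lemma}[cf.\ \cite{Lebeau}]\label{lem:compact}
Admissible functions are Lipschitz along rays. If $\gamma_i$ are rays for
metrics $g_i\to g$, locally uniformly bounded, then a subsequence converges to
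a ray for $g$.
\end{lemma}

\begin{proof}
A ray has countably many hyperbolic times. At all other times an admissible
$f$ has the bounded derivative $\sH f$. So $f$ is Lipschitz along the ray, and
is the integral of $\sH f$. This gives a subsequential limit $\gamma$. If
$\gamma(t_0)$ is glancing with preimage $\alpha$, then all preimages of
$\gamma_i(t)$ are close to $\alpha$ for $t$ near $t_0$ and large $i$, which
gives (1). If it is hyperbolic, then \eqref{eq:virial} shows that $\sigma$
increases strictly along $\gamma$ near $t_0$. Since $\sigma=0$ over $F$, this
gives (2).
\end{proof}

The same argument shows that a bounded ray extends as a ray to any finite
endpoint of its interval.

\begin{lemma}\label{lem:flat}
Along a ray in $(K,g_0)$ the momentum $\eta$ is constant. If
$c^2=1-|\eta|^2>0$, then $|x|^2=c^2(t-t_0)^2+b^2$ for some $t_0$ and $b\geq0$.
If $b=0$ the ray is straight on each side of $t_0$. In any case, if it is
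defined for all $t\ll0$, it is a straight line for $t\ll0$, and likewise for
$t\gg0$.
\end{lemma}

\begin{proof}
We have $\eta'=0$, $(|x|^2)'=2\sigma$ and $\sigma'=|x'|^2=c^2$. This gives
the formula, and $|\hat x'|=cb/|x|^2$. So $\hat x$ is locally constant if
$b=0$, and always has a limit as $t\to-\infty$. Hence $z(t)/t$ tends to a unit
vector $\omega$. Let $F'$ be the face containing $-\omega$. For $t\ll0$ the
ray lies where $K=K_{F'}$, so the component of its velocity along $\Span F'$
is constant. It must equal $\omega$, and since the speed is one there is no
other component.
\end{proof}

For a unit vector $\omega=(\omega_x,\omega_y)$ with $-\omega\in K\setminus F$,
let $\cN_\delta(\omega)$ be the open set of points of $\dot\Sigma$ such that
$x\neq0$, $|\hat x+\hat\omega_x|<\delta$, and all preimages have velocity
within $\delta$ of $\omega$. These points are heading almost straight for $F$.

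\begin{lemma}\label{lem:straight}
\begin{enumerate}
\item[(a)] For each $\delta>0$ there is $\delta'>0$ such that a ray in $K$ of
duration $T$ which ends in $\cN_{\delta'}(\omega)$ is contained in
$\cN_\delta(\omega)$, provided that $|g-g_0|+T|\pa g|\leq\delta'$ along it.
\item[(b)] Let $g_i\to g$ with $g(0)=g_0$, and let $\gamma_i\to\gamma$ be rays
for these metrics. Suppose that $\gamma_i(t_i)\in\cN_{\delta_i}(\omega)$,
where $\delta_i$, $t_i$ and $z(\gamma_i(t_i))$ tend to $0$. Then
$z\circ\gamma$ has left derivative $\omega$ at $t=0$.
\item[(c)] If a ray arrives at a hyperbolic point over $z=0$ at time $0$, then
$z\circ\gamma$ has a left derivative $\omega_-$ there. For each $\delta$ one
has $\gamma(t)\in\cN_\delta(\omega_-)$ for small $t<0$.
\end{enumerate}
The same statements hold with time reversed.
\end{lemma}

\begin{proof}
Let $F'$ contain $-\omega$. For small $\delta$ we have $K=K_{F'}$ near the
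wedge $|\hat x+\hat\omega_x|\leq\delta$, so the component $\eta'$ of $\zeta$
along $\Span F'$ is admissible there. Follow the ray backwards. While it
remains in the wedge, $|\sH\eta'|\leq C|\pa g|$ gives
$|\eta'-\omega|\leq C\delta'$. Since $|\omega|=1$, the full velocity is then
within $C\sqrt{\delta'}$ of $\omega$. Thus $x$ stays in a convex cone of
aperture $C\sqrt{\delta'}$ about $-\omega_x$, and the ray cannot leave the
wedge. This proves (a).

For (b), apply (a) to $\gamma_i$ on $[t_i-T,t_i]$ with $T$ small, integrate
the velocity, and let $i\to\infty$. For (c), dilate the ray about the origin
by factors $r_i^{-1}\to\infty$. A subsequence converges to a ray in $(K,g_0)$
with $b=0$, which has a constant velocity $\omega_-$ for $t<0$. Hence
$\gamma(-r_i)\in\cN_{\delta_i}(\omega_-)$ with $\delta_i\to0$, and (a) and (b)
apply.
\end{proof}

\begin{prop}\label{prop:closed}
A limit of $j$-geometric rays, for convergent metrics, is $j$-geometric.
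\end{prop}

\begin{proof}
Let $\gamma_i\to\gamma$, with $\gamma$ hyperbolic over $F\subset X_j$ at the
interior time $0$. We use adapted coordinates and argue by induction on
$\codim F$. Let $r_i$ be the minimum of $|x|$ along $\gamma_i$ on a small
fixed interval about $0$. It is attained at a time $t_i\to0$, and $r_i\to0$.

Suppose that $r_i>0$ along a subsequence. Translate $\gamma_i$ in $(t,y)$ and
dilate by $r_i^{-1}$. A subsequence converges to a ray $\beta$ in $(K,g_0)$,
defined on $\RR$, with $|x|\geq1$. It is $j$-geometric by induction. Let
$\omega_\pm$ be its velocities for $\pm t\gg0$. For every $\delta$ we have
$\beta(-R)\in\cN_\delta(\omega_-)$ for some $R$, and hence
$\gamma_i(t_i-Rr_i)\in\cN_\delta(\omega_-)$ for large $i$. By
Lemma~\ref{lem:straight}(b), the incoming velocity of $\gamma$ is $\omega_-$.
Likewise its outgoing velocity is $\omega_+$.

Suppose instead that $r_i=0$. Then $\gamma_i$ has a connecting ray $\beta_i$
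at $t_i$. Normalize it so that $\min|x|=1$ is attained at $t=0$, $y=0$. A
subsequence converges to a ray $\beta$ as before. By
Lemma~\ref{lem:straight}(a) for constant metrics, the velocities of $\beta_i$
at $\pm\infty$ converge to those of $\beta$. These are the one-sided
velocities of $\gamma_i$ at $t_i$, so (c) and (b) show again that $\beta$ is a
connecting ray for $\gamma$.
\end{proof}

We can now explain the proof. At frequency $h^{-1}$ we surround $X_j$ by an
absorbing layer of thickness $\rho\approx h^{1-\ep}$. By the energy identity,
this changes the solution by at most the first term on the right of
\eqref{eq:estimate}. The layer has volume $O(\rho^j)$, which after averaging
over the pole gives the gain $(j-1)/2$.

The main task is to show that the damped solution follows $j$-geometric rays
modulo $O(h^\infty)$. The layer is many wavelengths thick, so geometric optics
is available on every scale between $\rho$ and $1$. A singular ray which seems
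to leave a corner cannot come from the layer. On some intermediate scale it
must therefore miss the corner. On that scale it meets only faces of lower
codimension, and by induction we can trace it backwards. This produces the
connecting ray, whose incoming direction we then carry back to the original
scale. To keep directions from drifting across the $\log(1/h)$ dyadic scales,
we prove a propagation estimate which changes the scale by a power of $h$ in a
single step.

\section{Commutator constructions}\label{sec:comm}

Fix $j\in\{2,\ldots,n+1\}$ and $\ep\in(0,1)$. We consider sequences indexed by
$\nu$, with $h=h_\nu\to0$, and usually omit the index. A sequence is
\emph{negligible} if it is $O(h^N)$ for every $N$. Let $\rho$ be comparable to
$h^{1-\ep}$, and put
$$
\kappa=\ep/100,\qquad\lambda=h^{-\kappa}.
$$
Choose $\chi\in C_c^\infty((-1,16);[0,1])$ equal to $1$ on $[0,9]$, and let
\begin{equation}\label{eq:w}
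w_\rho(z)=\sum_{\codim F\geq j}\rho^{-\dim F}
\int_F\chi\big(\dist(z,z')^2/\rho^2\big)\,dz'.
\end{equation}
This function is uniformly bounded, is supported within $4\rho$ of $X_j$, and
is at least $c>0$ on $X_j(2\rho)$. Let $w=c_\nu h^{\ep/2}w_\rho$, with $c_\nu$
comparable to $1$.

\begin{Def}
Let $J$ be a bounded open interval. A \emph{damped wave} on $J$ is a sequence
$u\in L^2(\RR;\Dom d)$, with norms bounded by a power of $h^{-1}$, whose
Fourier transform in $t$ is supported in $|h\tau+1|\leq h^{\ep/2}$, and for
which
\begin{equation}\label{eq:damped}
h^2d^*du-(hD_t)^2u+iw\,hD_tu\quad\text{is negligible in }L^2(J\times X).
\end{equation}
\end{Def}

Until the end of Section~\ref{sec:tangential}, $u$ is a fixed damped wave. We
put
$$
U=(U_0,U_1,U_2)=(u,\ h\,du,\ hD_tu).
$$
Forms are extended by zero, an operation which commutes with $d$. We use
$d^*d$ because its form domain $\Dom d$, unlike that of $\Delta$, is invariant
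under diffeomorphisms of $X$.

\subsection*{Singular sequences and zooms}
Fix a chart, a nonzero $\varphi\in C_c^\infty(\RR^n)$, and
$\ell=h^{1-\ep/2}\ll\rho$. To $\alpha=(t,z,\zeta)$ we attach the wave packets
$$
e_\alpha(z')=e^{i(z'-z)\cdot\zeta/h}\varphi\big((z'-z)/\ell\big)\,dz^I,
$$
where the multi-index $I$ is suppressed. A \emph{singular sequence} is a
bounded sequence $\alpha_\nu$, defined for infinitely many $\nu$ and with
$t_\nu$ in a compact subset of $J$, such that $|\zeta_\nu|_g\to1$ and
$$
|\langle u(t_\nu),e_{\alpha_\nu}\rangle|\geq h^N\quad\text{for some fixed }N.
$$

A \emph{zoom} consists of an infinite set of indices, convergent centers
$(t_\nu,z_\nu)$, convergent scales $r=r_\nu$ with $c\rho\leq r\leq1$, an open
set $\cO\subset\RR^{1+n}$ and a polyhedral cone $K$. We use the coordinates
$((t-t_\nu)/r,(z-z_\nu)/r)$, again called $(t,z)$, and require that in them
$J\times X$ coincides with $\RR\times K$ on each compact subset of $\cO$ for
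large $\nu$. We leave $\zeta$ and the coefficients of forms unchanged. Then $h$
is replaced in \eqref{eq:damped} and in $U$ by
$$
\hbar=h/r,\qquad h\leq\hbar\leq Ch^\ep,
$$
and the metric is replaced by the convergent sequence $g(z_\nu+r\,\cdot)$.
Negligibility is unaffected. In a zoom, $\Sigma$, $\sH$ and rays refer to the
limit metric. The \emph{singular set} $S$ of the zoom is the closure, over
$\cO$, of the image in $\RR\times\dot\Sigma$ of all limits of singular
sequences whose indices belong to the zoom.

\subsection*{The operators}
Fix a zoom and a tangent cone $K'$ of $K$. Choose linear coordinates $(x,y)$
with $K'=C_x\times\RR^m_y$, and put $\theta=(\eta,\sigma)$, where
$\sigma=x\cdot\xi$. The maps
$$
\Phi_p(x,y)=(e^{p''}x,\,y+p'),\qquad p=(p',p'')\in\RR^m\times\RR,
$$
preserve $K'$. Their generators $V_l$ satisfy $\zeta(V_l)=\theta_l$. If
$K'=\RR^n$ we omit $x$, $\sigma$ and $p''$.

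A \emph{symbol} is a sequence $a(t,z,\theta)$, possibly matrix-valued,
supported in a fixed compact set over $\cO$, with
$|\pa^\beta a|\leq C_\beta\lambda^{|\beta|}$. It is \emph{adapted} if $K=K'$
within a distance $c/\lambda$ of the projection of its support. Write
$a=\int\hat a(t,z,p)e^{ip\cdot\theta}\,dp$. As in de Rham's regularization of
currents, we average pull-backs:
\begin{equation}\label{eq:Op}
\Op(a)v=\int\tilde\chi(\hbar^{1/2}p)\,
\Phi_{\hbar p/2}^*\big(\hat a(t,\cdot,p)\,\Phi_{\hbar p/2}^*v\big)\,dp.
\end{equation}
Here $\tilde\chi\in C_c^\infty$ is real, even and equal to $1$ near $0$, and
$t$ is a parameter. This operator enlarges supports by
$O(\hbar^{1/2})=o(1/\lambda)$. For scalar adapted $a$ it preserves $\Dom d$,
on $X$ or on $K'$, and
\begin{equation}\label{eq:dOp}
d\Op(a)=\Op(a)d+\Op(d_za\wedge).
\end{equation}

These operators belong to a standard calculus. In the variables $(y,\log|x|)$,
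with $(t,\hat x)$ as parameters, $\Phi_p^*$ is a translation times the
exponential of $p''$ times a constant matrix. This remains true after
conjugation by the power of $|x|$ which accounts for the volume form. Thus
\eqref{eq:Op} is a semiclassical Weyl operator whose symbol is an asymptotic
series in the $\hbar^l\pa_\sigma^la$, with leading term $a$. Since
$\lambda\leq C\hbar^{-1/100}$, the calculus of \cite[Chapter~4]{Zworski}
applies, uniformly in the parameters. It contains multiplication by smooth
functions of $z$. So $\Op(a)$ is uniformly bounded on $L^2$, and
$$
\Op(a)\Op(b)=\Op(ab)+O(\hbar\lambda^2),\qquad
\Op(a)^*=\Op(a^*)+O(\hbar\lambda^2),
$$
with errors microsupported in $\supp a$. We write $a\prec a'$ if $a'$ is
scalar and $|a'|\geq c>0$ on $\supp a$. The elliptic parametrix construction
then gives, for bounded $R$ in the calculus microsupported in $\supp a$,
\begin{equation}\label{eq:ell}
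\|RU\|\leq C\|\Op(a')U\|,\qquad|\langle RU,U\rangle|\leq C\|\Op(a')U\|^2.
\end{equation}
Here, and in similar inequalities below, negligible terms are omitted.

The $l$-th time derivative of $R$ is $O(\lambda^l)$, and
$\hbar\lambda\leq Ch^{\ep-\kappa}$. So $RU$ has its time spectrum in
$|\hbar\tau+1|\leq2h^{\ep/2}$, up to a negligible error. Hence
\begin{equation}\label{eq:time}
\|(\hbar D_t+1)RU\|+\|R(\hbar D_t+1)U\|\leq Ch^{\ep/2}\|\Op(a')U\|.
\end{equation}

\begin{lemma}\label{lem:packets}
\begin{enumerate}
\item[(a)] If $a$ is independent of $\nu$ and $\chi_2\in C_c^\infty(\RR^n)$,
then $\Op(a)\chi_2(\hbar D_z)$ is a semiclassical operator on $\RR^n$ with
principal symbol $a(t,z,\theta(z,\zeta))\chi_2(\zeta)$.
\item[(b)] Let $a$ be a scalar symbol, and let $\alpha$ be bounded in the
zoom. Modulo negligible errors, $\Op(a)^*e_\alpha$ is a superposition, with
polynomially bounded density, of packets $e_{\alpha'}$ with
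$\alpha'=\alpha+o(1/\lambda)$. It equals $0$, resp.\ $e_\alpha$, if $a=0$,
resp.\ $a=1$, within $c/\lambda$ of the point $(t,z,\theta)$ given by $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Insert a plane wave or a packet in \eqref{eq:Op} or its adjoint, and factor
out $e^{iz'\cdot\zeta/\hbar}$. The remaining phase is
$$
(\Phi_{\hbar p}z'-z')\cdot\zeta/\hbar=p\cdot\theta(z',\zeta)+O(\hbar|p|^2),
$$
and $\hat a$ decays rapidly in $|p|/\lambda$. Taylor expansion in $\hbar$
gives an asymptotic series in the derivatives of $a$ at
$(t,z',\theta(z',\zeta))$. This proves (a). In the zoom a packet has width
$\ell/r=O(h^{\ep/2})$, and each derivative of $\varphi$ in the series comes
with the factor $\hbar r/\ell=h^{\ep/2}$. So the resulting amplitude has the
support and the derivative bounds of the original one. Expanding it in
packets, only $|\zeta'-\zeta|\leq h^{\ep/4}$ contributes. The last assertion
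is read off from the series.
\end{proof}

The form of \eqref{eq:w} is chosen so that $w$ belongs to the calculus in
every zoom.

\begin{lemma}\label{lem:w}
Within $c'/\lambda$ of the projection of the support of an adapted symbol,
$|V_{l_1}\cdots V_{l_N}w|\leq C_Nh^{\ep/2}\lambda^N$.
\end{lemma}

\begin{proof}
In the zoom, \eqref{eq:w} holds with $\rho/r$ in place of $\rho$. If
$\rho/r\geq c''/\lambda$, direct differentiation suffices. Otherwise, with
$c''$ small, the integrals only involve the region where $K=K'$. There
$\Phi_p$ preserves the faces for small $p$. In the formula for
$w_\rho(\Phi_pz)$ substitute $\Phi_pz'$ for $z'$. The Jacobian is smooth, and
all $p$-derivatives of $\dist(\Phi_pz,\Phi_pz')^2$ are $O(|z-z'|^2)$. So all
$p$-derivatives of $w_\rho(\Phi_pz)$ at $p=0$ are bounded.
\end{proof}

\subsection*{The commutator}
Let $G_l$ be the symmetric endomorphism of forms such that
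$\langle G_lv,v\rangle$ is the derivative in $p_l$, at $p=0$, of the squared
$L^2$ norm of $v$ for the metric $\Phi_p^*g$. In an orthonormal frame,
\begin{equation}\label{eq:G}
(G_le,e)=(\operatorname{div}V_l)|e|^2
-\sum_{i,k}(\mathcal L_{V_l}g)_{ik}(\iota_ie,\iota_ke).
\end{equation}
Inner products are linear in the first slot. For real $a$, define the
Hermitian matrix $\sfc[a]$ by
\begin{equation*}\begin{split}
(\sfc[a]U,U)={}&\sum_l\pa_{\theta_l}a\,\big((G_lU_2,U_2)-(G_lU_1,U_1)\big)\\
&+2\Im(U_1,d_za\wedge U_0)-2\,\pa_ta\,\Re(U_2,U_0).
\end{split}\end{equation*}
It is linear in the first derivatives of $a$, so it obeys the chain rule.

\begin{prop}\label{prop:comm}
\begin{enumerate}
\item[(a)] If $b\prec b'$ are real adapted symbols, then
$$
\Re\langle\Op(\sfc[b^2])U,U\rangle\geq-Ch^{\ep/2}\lambda^4\|\Op(b')U\|^2.
$$
\item[(b)] If $|\zeta|=1$, $\iota_\zeta e=0$ and $E=(e,\,i\zeta\wedge e,\,-e)$,
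then at $\theta=\theta(z,\zeta)$ we have $(\sfc[a]E,E)=2|e|^2\,\sH a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a=b^2$, $A=\Op(a)$, $B=\Op(b)$ and $m=\|\Op(b')U\|$. Pulling back both a
form and the metric preserves the norm, so
$\mathcal L_{V_l}^*=-\mathcal L_{V_l}-G_l$. Taking adjoints in \eqref{eq:Op}
and replacing $p$ by $-p$ therefore gives
$$
A^*-A=\frac\hbar i\sum_l\Op(\pa_{\theta_l}a\,G_l)+O(\hbar^2\lambda^4).
$$
Pair \eqref{eq:damped} with $Au$. Up to a negligible term,
$$
\langle U_1,\hbar\,dAu\rangle-\langle U_2,\hbar D_tAu\rangle
+i\langle wU_2,Au\rangle=0.
$$
Take imaginary parts and use \eqref{eq:dOp}, \eqref{eq:ell} and
$2i\Im\langle v,Av\rangle=\langle(A^*-A)v,v\rangle$. The result is
$$
\Re\langle\Op(\sfc[a])U,U\rangle
=-2\hbar^{-1}\Re\langle w\hbar D_tu,Au\rangle+O(\hbar\lambda^4m^2).
$$
Now $A=B^*B+O(\hbar\lambda^2)$ and $[\hbar D_t,B]=O(\hbar\lambda)$, while
$[w,B]=O(h^{\ep/2}\hbar\lambda^2)$ by Lemma~\ref{lem:w}. Hence
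$$
\Re\langle w\hbar D_tu,Au\rangle
=\langle w\hbar D_tBu,Bu\rangle+O(h^{\ep/2}\hbar\lambda^2m^2).
$$
The function $w\geq0$ is independent of $t$, and $Bu$ has negative time
frequencies up to a negligible error. So the first term on the right is
nonpositive up to such an error. This proves (a).

For (b), note that $\iota_i(\zeta\wedge e)=\zeta_ie-\zeta\wedge\iota_ie$.
Since $\iota_\zeta e=0$ and $|\zeta|=1$, we get
$$
(\iota_i(\zeta\wedge e),\iota_k(\zeta\wedge e))
=\zeta_i\zeta_k|e|^2+(\iota_ie,\iota_ke).
$$
By \eqref{eq:G}, the coefficient of $\pa_{\theta_l}a$ in $(\sfc[a]E,E)$ is
$(\mathcal L_{V_l}g)(\zeta,\zeta)|e|^2=2|e|^2\,\sH\theta_l$. The other two
terms are $2(\zeta,d_za)|e|^2$ and $2\pa_ta\,|e|^2$.
\end{proof}

\section{Elliptic estimates}\label{sec:elliptic}

The only information about the domain of $\Delta$ that we need comes from the
Lipschitz invariance of the de Rham complex, used as by Picard \cite{Picard}.

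\begin{lemma}\label{lem:HS}
On a Lipschitz polyhedral cone $C$, the operator $1_{|x|<R}(\Delta_C+1)^{-1}$
is compact. On $X$, for $\Psi\in C_c^\infty((0,\infty))$ and $h\leq\rho\leq1$,
\begin{equation}\label{eq:HS}
\|1_{X_j(\rho)}\Psi(h\sqrt\Delta)\|_{\mathrm{HS}}^2\leq C\rho^jh^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ be bi-Lipschitz to the unit ball. Pull-back is an isomorphism of the
complexes $(L^2,d)$ on $Q$ and on the ball. The kernels of the Laplacians thus
have the same dimension. Their nonzero eigenvalues are the min-max values of
$\|dv\|^2/\dist(v,\ker d)^2$, each taken twice, and so they are comparable. By
Weyl's law on the ball, the inclusion $\Dom d\cap\Dom d^*\to L^2(Q)$ lies in
the Schatten class $\mathfrak S_{2n}$, with norm controlled by the Lipschitz
constants. After localization this gives the first assertion.

Let $D=d+d^*$. For a ball of radius $h$, choose cutoffs $\chi_0,\ldots,\chi_n$
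on the scale $h$, equal to $1$ on the ball, with $\chi_{l-1}=1$ on
$\supp\chi_l$. After dilation by $h^{-1}$ they localize to a set $Q$ as above,
with uniform constants. For $\Theta\in C_c^\infty(\RR)$, H\"older's inequality
gives
$$
\|\chi_l\Theta(hD)\|_{\mathfrak S_{2n/l}}\leq
C\|\chi_{l-1}\Theta(hD)\|_{\mathfrak S_{2n/(l-1)}}
+C\|\chi_{l-1}hD\,\Theta(hD)\|_{\mathfrak S_{2n/(l-1)}}.
$$
By induction $\|\chi_n\Theta(hD)\|_{\mathrm{HS}}\leq C$. Finally, $X_j(\rho)$
is covered by $O(\rho^jh^{-n})$ balls of radius $h$.
\end{proof}

Next we show that approximate solutions have little mass within a bounded
number of wavelengths of the boundary. The induction is modeled on the proof
of the Mourre estimate by Froese and Herbst \cite{FH}. Put
$P=\hbar^2d^*d-1$ and $\|v\|_1^2=\|v\|^2+\|\hbar\,dv\|^2$, and let
$\|\cdot\|_{-1}$ be the norm on the dual of $\Dom d$.

\begin{lemma}\label{lem:layer}
Let $K$ be a Lipschitz polyhedral cone, and let the metric range over a
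uniformly positive $C^1$ bounded family. For $R,\delta>0$ there is $C$ such
that, for small $\hbar$ and all $v\in\Dom d$ supported in a fixed compact set,
\begin{equation}\label{eq:layer}
\|(v,\hbar\,dv)\|_{L^2(\dist(z,\pa K)<R\hbar)}
\leq\delta\|v\|_1+C\|Pv\|_{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Dilate so that $\hbar=1$. It suffices to bound $v$ for all $R$, since pairing
$Pv$ with a cutoff times $v$ then bounds $dv$.

Consider first a proper face $F$, a constant metric, and the orthogonal
splitting $K_F=C_x\times\RR^m_y$. The operator $\Delta_C$ has no eigenvalues.
Indeed, by dilation, one positive eigenvalue would make every positive number
an eigenvalue. The dilates of an element of the kernel would concentrate at
the vertex, contradicting Lemma~\ref{lem:HS}. Using that lemma again, we get
$$
\sup_{E\leq1}\|1_{|x|<R}1_{[E-\mu,E+\mu]}(\Delta_C)\|\to0
\quad\text{as }\mu\to0.
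$$
The Fourier transform in $y$ turns the Laplacian of $K_F$ into
$\Delta_C+|\eta|^2$. The range of $\Pi=1_{[1-\mu,1+\mu]}(d^*d)$ lies in that
of $1_{[1-\mu,1+\mu]}(\Delta)$, and
$\|(1-\Pi)v\|\leq C\mu^{-1}\|Pv\|_{-1}$. Therefore
\begin{equation}\label{eq:model}
\|v\|_{L^2(|x|<R)}\leq\delta\|v\|_1+C_\delta\|Pv\|_{-1}
\quad\text{on }K_F.
\end{equation}
With $2\delta$ in place of $\delta$, this estimate is stable under small
$L^\infty$ changes of the metric. So it holds uniformly for metrics which are
close enough to a constant metric from a compact family.

We now bound $v$ in the $R$-neighborhood of each proper face $F$, for all $R$
and $\delta$, by induction on $\dim F$. Take a partition $\sum\chi_i^2=1$ on a
scale $L\gg C_\delta/\delta$, with bounded overlap. Consider the $\chi_i$
whose supports meet this neighborhood. By \eqref{eq:poly}, each support either
lies within a distance $R'(L)$ of the faces of smaller dimension, or has an
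$L$-neighborhood in which $K=K_F$. The first kind is covered by induction. For
the second kind, the metric varies by $O(L\hbar)$ in that neighborhood, and
\eqref{eq:model} applies to $\chi_iv$. It remains to sum, using
\[
\sum_i\|P\chi_iv\|_{-1}^2\leq C\|Pv\|_{-1}^2+CL^{-2}\|v\|_1^2.\qedhere
\]
\end{proof}

This allows us to evaluate commutators with ordinary semiclassical defect
measures on $\RR^n$, with $t$ as a parameter; see \cite{GLe} and
\cite[Chapter~5]{Zworski}.

\begin{lemma}\label{lem:measure}
Let $b\prec b'$ be real adapted symbols with
$$
\|\Op(b)U\|\geq h^N,\qquad\|\Op(b')U\|\leq\lambda^3\|\Op(b)U\|,
$$
and let $V=\Op(b)U/\|\Op(b)U\|$. Along a subsequence, the trace $\mu$ of the
defect measure of $V$ is a probability measure carried by $|\zeta|=1$, and
$$
\Re\langle\Op(\sfc[\phi])V,V\rangle\to\frac23\int\sH\phi\,d\mu
$$
for every fixed real $\phi(t,z,\theta)\in C_c^\infty$. If all $\supp b$ lie in
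a closed set, then $\mu$ is carried by its preimage.
\end{lemma}

\begin{proof}
Let $v=V_0$. Since $h^{\ep/2}\lambda^3\to0$, the formulas
\eqref{eq:dOp}--\eqref{eq:time} give $V_1=\hbar\,dv+o(1)$ and $V_2=-v+o(1)$.
Pair \eqref{eq:damped} with $\Op(b)f$, where $f\in L^2(\RR;\Dom d)$ on $K'$,
and move $\Op(b)$ to the other side. The same formulas and $w=O(h^{\ep/2})$
show that $\|Pv\|_{-1}\to0$ in $L^2_t$. By Lemma~\ref{lem:layer}, the mass of
$V$ within $2\hbar$ of $\pa K'$ tends to $0$.

Split a test form on $\RR^n$ by a cutoff on the scale $\hbar$ into a part
supported in the interior of $K'$ and a part which meets $K'$ only in this
layer. We conclude that $\|Pv\|_{-1}\to0$ also for the operator on $\RR^n$,
without boundary. Transplant $v$ to a torus. By the spectral theorem it is
$o(1)$-close, in $\|\cdot\|_1$, to $1_{[1/2,2]}(\hbar^2d^*d)v$. All powers of
$\hbar^2\Delta$ are bounded on this form, so it is bounded in every
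semiclassical Sobolev space. Thus no mass escapes to $|\zeta|=\infty$, and
$\mu$ is a probability measure.

By the equations just obtained, the matrix defect measure takes its values on
vectors $(e,i\zeta\wedge e,-e)$ with $\iota_\zeta(\zeta\wedge e)=e$. For
$e\neq0$ this means that $\iota_\zeta e=0$ and $|\zeta|=1$, and then the
vector has squared length $3|e|^2$. The limit follows from
Lemma~\ref{lem:packets}(a) and Proposition~\ref{prop:comm}(b). The last
assertion holds because $\Op(a)V$ is negligible if $a$ vanishes near
$\supp b$.
\end{proof}

We twice use the following pigeonhole principle. Suppose that $m_0\geq h^N$
and that $m_l=O(h^{-N'})$ for each $l$, with $N'$ fixed. Then for some $l$,
along a subsequence,
\begin{equation}\label{eq:pigeon}
m_l\geq h^N,\qquad m_{l+1}\leq\lambda m_l.
\end{equation}
Indeed, the first $l$ for which the second inequality holds is bounded in
terms of $(N+N')/\kappa$.

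\begin{lemma}\label{lem:detect}
Let $b$ be a real adapted symbol and $c>0$. If $b=1$ within $c/\lambda$ of a
singular sequence, then $\Op(b)U$ is not negligible. Conversely, if $\Op(b)U$
is not negligible, there is a singular sequence within $c/\lambda$ of
$\supp b$. Distances are measured in $(t,z,\theta)$.
\end{lemma}

\begin{proof}
The time derivatives of $u$ are polynomially bounded. So the inequality
defining a singular sequence persists, up to a factor $2$, on time intervals
of length a power of $h$. The first claim follows from
Lemma~\ref{lem:packets}(b).

For the second, choose adapted symbols $b=b_0\prec b_1\prec\cdots$ supported
within $c/2\lambda$ of $\supp b$. By \eqref{eq:pigeon},
Lemma~\ref{lem:measure} applies to some $b_l$. Thus the normalized form
$\Op(b_l)u$ has a nonzero defect measure carried by $|\zeta|=1$. The widths of
the packets in $z$ and $\zeta$ tend to $0$ in the zoom, so this measure can be
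computed from the squares of the normalized wave packet coefficients. Hence
$|\langle\Op(b_l)u(t_\nu),e_{\alpha_\nu}\rangle|\geq h^{N''}$ for a bounded
sequence with $|\zeta_\nu|\to1$. Now apply Lemma~\ref{lem:packets}(b).
\end{proof}

\begin{lemma}\label{lem:absorb}
No singular sequence lies within distance $\rho$ of $X_j$.
\end{lemma}

\begin{proof}
Use the original coordinates. Let $\chi\prec\chi'$ be cutoffs in $(t,z)$ on
the scale $\rho$, supported where $w\geq ch^{\ep/2}$, and let $m=\|\chi'U\|$.
As in \eqref{eq:time}, $\chi U_2=-\chi u+O(h^{\ep/2}m)$. Pair
\eqref{eq:damped} with $\chi^2u$. The imaginary part gives
$h^{\ep/2}\|\chi u\|^2\leq Ch^\ep m^2$. The real part then gives
$\|\chi U\|^2\leq Ch^{\ep/2}m^2$. By iteration with nested cutoffs, $U$ is
negligible within $\rho/2$ of the sequence in question. Since $\ell\ll\rho$,
that sequence is not singular.
\end{proof}

\section{The positive commutator estimate}\label{sec:barrier}

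All our propagation results are applications of the next proposition. The
commutant is of the kind used in \cite{MS,Vasy:corners,Vasy:forms}. The point
here is that the region it protects is determined up to $O(1/\lambda)$.

\begin{prop}\label{prop:barrier}
Fix a zoom and a cone $K'$ as above. Let $\phi_i,\psi_l$ be two finite
nonempty families of smooth real functions of $(t,z,\theta)$, and let $Z_c$ be
the set where all of them are $\geq c$. Suppose that:
\begin{enumerate}
\item $Z_0$ lies over a compact subset of $\cO$;
\item $K=K'$ on the projection of the open set where all the functions are
positive;
\item $\sH\phi_i<0$ for all $i$ at the points with $|\zeta|=1$ which map into
$Z_0$.
\end{enumerate}
If there is a singular sequence in $Z_{10/\lambda}$, then there is one in
$Z_{1/\lambda}$ with $\min_l\psi_l\leq10/\lambda$, defined on a subset of the
same indices.
\end{prop}

\begin{proof}
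Suppose not. We add $R^2-|\theta|^2$ to the $\psi_l$ to make $Z_0$ compact.
For large $R$ this function is at least $1$ along singular sequences over the
compact set in (1). Let $\chi_0(s)=e^{-1/s}$ for $s>0$ and $\chi_0(s)=0$
otherwise. Let $\chi_1$ be smooth, zero for $s\leq0$, positive for $s>0$, and
$1$ for $s\geq1$. For $4\leq c\leq5$ put
$$
a_c=\prod_i\chi_0(\lambda\phi_i-c)\prod_l\chi_1(\lambda\psi_l-c),\qquad
m(c)=\|\Op(a_c)U\|.
$$
These are adapted symbols, and $a_c\prec a_{c'}$ for $c'<c$. By
Lemma~\ref{lem:detect} and \eqref{eq:ell}, $m(5)$ is not negligible. By
\eqref{eq:pigeon} there are $c'<c$ such that, along a subsequence,
$m(c)\geq h^N$ and $m(c')\leq\lambda m(c)$.

Since $s^2\chi_0'=\chi_0$, the chain rule gives
$$
\sfc[a_c^2]=\lambda\sum_ib_i^2\,\sfc[\phi_i]+\lambda e,\qquad
b_i=\frac{\sqrt2\,a_c}{\lambda\phi_i-c}.
$$
Here the $b_i$ and $e$ are symbols, and $e$ is supported in the part of
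$Z_{4/\lambda}$ where $\min\psi_l\leq6/\lambda$. By our assumption,
Lemma~\ref{lem:detect} and \eqref{eq:ell}, $\Op(e)U$ is negligible.

Let $B_i=\Op(b_i)$. From $\sqrt2\,a_c=(\lambda\phi_i-c)b_i$ we get
$m(c)\leq C\lambda\|B_iU\|+C\hbar\lambda^3m(c')$. Hence
$$
m(c')\leq C\lambda^2\|B_iU\|.
$$
So Lemma~\ref{lem:measure} applies to each $b_i$. Cut off $\phi_i$ outside a
neighborhood of $Z_0$. By (3), along a subsequence,
$$
\Re\langle\Op(\sfc[\phi_i])B_iU,B_iU\rangle\leq-c_1\|B_iU\|^2,\qquad c_1>0.
$$
The composition formula now gives
$$
\Re\langle\Op(\sfc[a_c^2])U,U\rangle
\leq(-c_2\lambda^{-3}+C\hbar\lambda^3)\,m(c')^2,\qquad c_2>0.
$$
This contradicts Proposition~\ref{prop:comm}(a), because
$h^{\ep/2}\lambda^7\to0$ and $m(c')$ is bounded below by a power of $h$.
\end{proof}

\section{Normal propagation}\label{sec:normal}

In this section and the next we prove the following statement by induction on
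$k$.
\begin{quote}
$(\mathrm E_k)$\ \ In every zoom, a $j$-geometric ray in $S$, defined on
$[t_0,t_1]$ with $t_0\leq t_1$ and starting over a face of codimension $k$,
extends backwards in time as a $j$-geometric ray in $S$.
\end{quote}
Assume $(\mathrm E_{k'})$ for all $k'<k$. By Zorn's lemma and the remark after
Lemma~\ref{lem:compact}, a $j$-geometric ray in $S$ can then be continued
backwards until it reaches a face of codimension $\geq k$ or leaves every
compact subset of $\cO$.

Fix a zoom and a point of a face $F$ of codimension $k$. After recentering the
zoom and making a linear change of variables, we may assume that this point is
$t=0$, $z=0$, and that $(x,y)$ are adapted coordinates for the limit metric.

We first prove two lemmas on changes of scale, for $k\geq j$. Let $\omega$ be
a unit vector, and fix a sign with $\pm\omega\in K\setminus F$. Let $F'$ be
the face containing $\pm\omega$, and let $\eta'$ be the component of $\zeta$
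along $\Span F'$. We use the calculus for $K'=K_{F'}$. Choose an open convex
cone
$$
\cC=\{x:\ l_i(x)>0\text{ for all }i\}\ni\pm\omega_x,
$$
defined by finitely many linear forms, so narrow that $K=K'$ near
$\{x\in\overline\cC\setminus0\}$. Fix $c_0>0$ with
$l_i(\pm\hat\omega_x)\geq2c_0$ for all $i$. Call $x$ \emph{central} if
$l_i(\hat x)\geq c_0$ for all $i$. The \emph{error} of a singular sequence is
$\limsup(|t|+|z|+|\eta'-\omega|)$.

Consider a singular sequence with $x_\nu\in\cC$ and error less than a small
$\mu$. By Lemma~\ref{lem:absorb},
\begin{equation}\label{eq:lower}
|x_\nu|\geq c\rho/r\geq ch.
\end{equation}
So for scales $R_\nu$ with $|x_\nu|\leq R_\nu\leq\mu$ we can form, along a
subsequence, the \emph{subzoom} with centers $(t_\nu,0,y_\nu)$ and relative
scales $R_\nu$. Its cone is $K$, and its domain contains a ball of radius
$c/\mu$. Its limit metric is $g_0+O(\mu)$ in $C^1$ on bounded sets. In the
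subzoom our sequence has $t=0$, and we may assume that $z\to z_1$, with
$|z_1|\leq1$. In these coordinates put
\begin{equation}\label{eq:phis}\begin{split}
\phi_1&=\mu^{3/4}(2-t)-\big(|\eta'-\omega|^2+\mu^{3/2}\big)^{1/2},\\
\phi_2&=\mu^{1/4}(2-t)-\big(|z-z_1-t\omega|^2+\mu^{1/2}\big)^{1/2}.
\end{split}\end{equation}
Both are bounded below by positive constants along the sequence. Over a fixed
bounded set, $\phi_1\geq0$ implies $|\eta'-\omega|\leq C\mu^{3/4}$, and hence
$|\sH z-\omega|\leq C\mu^{3/8}$ when $|\zeta|=1$. Also $|\sH\eta'|\leq C\mu$.
At such points, for small $\mu$,
\begin{equation}\label{eq:mono}
\sH\phi_1\leq-\mu^{3/4}+C\mu<0,\qquad
\sH\phi_2\leq-\mu^{1/4}+C\mu^{3/8}<0.
\end{equation}

\begin{lemma}[An outgoing singularity misses the corner on some scale]
\label{lem:down}
Take the sign $+$. If there are central singular sequences with arbitrarily
small error, then there are singular sequences with arbitrarily small error
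for which $x_\nu$ lies in $\cC$ and is not central.
\end{lemma}

\begin{proof}
Given a central sequence with error less than $\mu$, take $R_\nu=|x_\nu|$.
Apply Proposition~\ref{prop:barrier} in the subzoom with $\phi_1,\phi_2$ and
$\psi_i=l_i(x)$. On $Z_0$ we have $t\leq1$ and
$$
0\leq l_i(x)\leq C+t\,l_i(\omega_x)+C\mu^{1/4}(2-t).
$$
Since $l_i(\omega_x)>0$, the set $Z_0$ lies over a bounded set independent of
$\mu$, and \eqref{eq:mono} applies. We obtain a singular sequence with
$x\in\cC$ and $\min l_i(x)\leq10/\lambda$ in the subzoom. In the original zoom
its error is at most $C\mu^{3/4}$.

If it has a noncentral subsequence, we stop. Otherwise
$|x_\nu^{\mathrm{new}}|\leq Ch^\kappa|x_\nu|$ in the original zoom, and we
repeat. By \eqref{eq:lower} the process stops within $1/\kappa+1$ steps. This
bound is independent of $\mu$, so the final error tends to $0$ with the
initial one.
\end{proof}

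\begin{lemma}[An incoming singularity is visible on the larger scale]
\label{lem:up}
Take the sign $-$. Suppose that for every $\mu>0$ there is a singular sequence
with error less than $\mu$ and $|\hat x_\nu+\hat\omega_x|<\mu$. Then $S$
contains points in $\cN_\delta(\omega)$ with $|t|+|z|<\delta$, for every
$\delta>0$.
\end{lemma}

\begin{proof}
Take such a sequence. If $|x_\nu|$ does not tend to $0$, we stop. Otherwise
let $R_\nu=\min(\lambda^{1/2}|x_\nu|,\mu)$, so that $z_1=0$. In
Proposition~\ref{prop:barrier}, take for the $\phi_i$ the two functions
\eqref{eq:phis} together with all the $l_i(x)$, and take $\psi=t+1$. The
$l_i(x)$ decrease along $\sH$ on $Z_0$, because now $l_i(\omega_x)<0$. In the
subzoom our sequence has $l_i(x)\geq c_0\lambda^{-1/2}$, so it lies in
$Z_{10/\lambda}$.

We obtain a singular sequence with $t\to-1$, $|z+\omega|\leq4\mu^{1/4}$ and
$|\eta'-\omega|\leq4\mu^{3/4}$ in the subzoom. In the original zoom it
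satisfies the hypothesis with $C\mu^{1/4}$ in place of $\mu$, and
$|x_\nu^{\mathrm{new}}|\geq cR_\nu$. By \eqref{eq:lower}, within $2/\kappa+2$
steps we reach a sequence which has a limit point with $x\neq0$. If the
initial $\mu$ was small enough, this point has the required properties.
\end{proof}

\begin{prop}[Normal propagation]\label{prop:normal}
Assume $(\mathrm E_{k'})$ for $k'<k$. Then $(\mathrm E_k)$ holds for rays
$\gamma$ which start at a hyperbolic point $q$.
\end{prop}

\begin{proof}
We use the coordinates above, with $t_0=0$. Suppose that we have points
$(t_i,q_i)\in S$ with $\sigma(q_i)<0$ which tend to $(0,q)$. By
\eqref{eq:virial}, $\sigma$ remains negative along backward rays from these
points for a fixed time. So these rays avoid $F$, and by induction they exist
in $S$, as $j$-geometric rays, for that time. By Lemma~\ref{lem:compact} and
Proposition~\ref{prop:closed}, a subsequence converges to a $j$-geometric ray
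$\gamma_-$ in $S$ which ends at $q$.

If $k<j$, or if $\gamma$ is a single point, then any such $\gamma_-$ gives the
required extension. To find the $q_i$, apply Proposition~\ref{prop:barrier}
with $K'=K$ and
$$
\phi=\mu^2-\sigma-t^2-|Y-Y(q)|^2,\qquad\psi=\sigma+\mu^2.
$$
Both are positive at $(0,q)$. On $Z_0$ we have $t^2+|Y-Y(q)|^2\leq2\mu^2$, so
$\sH\phi<0$ for small $\mu$ by \eqref{eq:virial}. We obtain points of $S$ with
$\sigma=-\mu^2$, which tend to $(0,q)$ as $\mu\to0$.

Now let $k\geq j$, and let $\gamma$ have outgoing velocity $\omega_+$. By
Lemma~\ref{lem:straight}(c) and the definition of $S$,
Lemma~\ref{lem:down} applies with $\omega=\omega_+$. It gives noncentral
singular sequences with errors less than $\mu_i\to0$. For the $i$-th sequence
form the subzoom with $R_\nu=|x_\nu|$. Its singular set $S_i$ contains the
limit $p_i$ of the sequence, at $t=0$, $y=0$, $|x|=1$. The limit metrics of
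these subzooms tend to $g_0$, and their domains exhaust $\RR^{1+n}$. We may
assume that $p_i$ converges to a point $p$. It has velocity $\omega_+$, and
$x(p)\in\overline\cC$ is not parallel to $(\omega_+)_x$.

Continue $p_i$ backwards to a $j$-geometric ray $\beta_i$ in $S_i$, as far as
the induction allows. By Lemma~\ref{lem:flat}, along any ray in $(K,g_0)$
ending at $p$ we have
$$
|x(t)|=|x(p)+t(\omega_+)_x|\geq c>0.
$$
By Lemma~\ref{lem:compact}, the $\beta_i$ therefore cannot reach $F$ within a
bounded time as $i\to\infty$. A subsequence converges to a $j$-geometric ray
$\beta$ in $(K,g_0)$, defined on $(-\infty,0]$, which misses $F$. Extend it to
$t>0$ as the straight line with velocity $\omega_+$. This line stays in the
region where $K=K'$ and is parallel to $F'$, so it consists of glancing
points. Thus $\beta$ is a $j$-geometric ray on $\RR$. Let $\omega_-$ be its
velocity for $t\ll0$.

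For every $\delta$ there is $R$ with $\beta(-R)\in\cN_\delta(\omega_-)$. For
large $i$ the point $\beta_i(-R)$ of $S_i$ lies in the same open set, and
hence so does a nearby limit of a singular sequence. In the original zoom that
sequence has $|t|+|z|\leq C(R+1)\mu_i$. So Lemma~\ref{lem:up} applies with
$\omega=\omega_-$. It gives points $(t_i,q_i)\in S$ with
$q_i\in\cN_{\delta_i}(\omega_-)$, where $\delta_i$, $t_i$ and $z(q_i)$ tend to
$0$. They have $\sigma<0$, and they tend to $(0,q)$ because $\eta$ is constant
along $\beta$. By Lemma~\ref{lem:straight}(b), the resulting ray $\gamma_-$
has incoming velocity $\omega_-$. Joining it to $\gamma$ gives a $j$-geometric
ray, with $\beta$ as the connecting ray at time $0$.
\end{proof}

\section{Tangential propagation}\label{sec:tangential}

At glancing points we use the polygonal construction of Melrose and
Sj\"ostrand \cite{MS}, in the form given by Lebeau \cite{Lebeau}.

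\begin{prop}[Tangential propagation]\label{prop:tangential}
Assume $(\mathrm E_{k'})$ for $k'<k$. Then $(\mathrm E_k)$ holds.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:normal} it remains to treat a glancing initial point
$(0,q_0)$ over $F$. Definition~\ref{def:geom} imposes no condition there, so
it suffices to construct some $j$-geometric ray in $S$ which ends at this
point.

Let $(t',q)\in S$ be a nearby glancing point over $F$, with preimage $\alpha$,
and put $W=\sH Y(\alpha)$. For $\delta,\tau>0$ consider $\psi=t-t'+\tau$ and
$$
\phi=\delta(t'-t+2\tau)-\big(|Y-Y(q)-(t-t')W|^2+\delta^2\tau^2\big)^{1/2}.
$$
Both are positive at $(t',q)$. On $Z_0$ we have $Y=Y(q)+O(\tau)$, and every
unit covector with such $Y$ is close to $\alpha$. So there is
$\tau=\tau(\delta)\leq\delta$, locally uniform in $q$, for which
$\sH\phi\leq-\delta+|\sH Y-W|<0$ on $Z_0$. Proposition~\ref{prop:barrier}
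gives a point $(t'-\tau,q')\in S$ with
\begin{equation}\label{eq:jump}
|Y(q')-Y(q)+\tau W|\leq3\delta\tau.
\end{equation}

Start from $(0,q_0)$ and move backwards as follows. At a glancing point over
$F$, make the jump \eqref{eq:jump}. From any other point, follow a
$j$-geometric ray in $S$ until it reaches a glancing point over $F$. This is
possible by induction and Proposition~\ref{prop:normal}. Interpolate $Y$
linearly across the jumps. After finitely many jumps we obtain a function
$Y_\delta$ on a fixed interval $[-c,0]$, with a Lipschitz constant independent
of $\delta$.

Let $Y_0$ be a uniform limit as $\delta\to0$. Let $T$ be the closed set of
times at which $Y_0(t)$ is the coordinate of a glancing point over $F$, and
call this point $\gamma(t)$. Since $S$ is closed, $(t,\gamma(t))\in S$. A
compact interval disjoint from $T$ contains no jumps for small $\delta$. By
Proposition~\ref{prop:closed}, a diagonal subsequence converges on each
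component of the complement of $T$ to a $j$-geometric ray in $S$. This defines
$\gamma$ on $[-c,0]$, with $Y\circ\gamma=Y_0$.

Let $t'\in T$, and let $\alpha$ be the preimage of $\gamma(t')$. Then $\gamma$
is continuous at $t'$. Near $t'$ all covectors occurring in the construction
are close to $\alpha$, so $Y_\delta'$ is close to $\sH Y(\alpha)$, both on the
rays and on the jumps. Hence $Y_0'(t')=\sH Y(\alpha)$, and in particular
$x=o(|t-t'|)$. If $V$ is tangent to $F$, then $\zeta(V)$ is a smooth function
of $Y$ plus a smooth function on $\Sigma$ which vanishes at $x=0$. So
Definition~\ref{def:ray}(1) holds at $t'$ for all admissible functions.
\end{proof}

This completes the induction. Let $\WF_h(u)$ be the usual semiclassical wave
front set of the extension of $u$ by zero, with $t$ as a parameter.

\begin{thm}\label{thm:damped}
Let $u$ be a damped wave on $J$, and let
$S=\pi(\WF_h(u)\cap(J\times\Sigma))$. Every point $(t,q)\in S$ is the end of
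a $j$-geometric ray in $S$ defined on $J\cap(-\infty,t]$.
\end{thm}

\begin{proof}
In a chart, take the zoom with $r=1$. Limits of singular sequences lie in
$\WF_h(u)$. Conversely, let $b$ be a fixed symbol equal to $1$ near the image
of a point of $\WF_h(u)\cap(J\times\Sigma)$, in the calculus of the face
through that point. Then $\Op(b)u$ is not negligible, by
Lemma~\ref{lem:packets}(b). By Lemma~\ref{lem:detect} there is a singular
sequence near $\supp b$. So $S$ agrees locally with the singular set of the
zoom. Now apply $(\mathrm E_k)$ for all $k$, and the compactness of $X$.
\end{proof}

\section{Regularity of the diffracted wave}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Normalize $\|f\|_{H^{-N}}=1$. Negligibility will be uniform in $f$. Let
$\rho=h^{1-\ep}/5$, and let $\mathcal M$ be the weighted norm of $u_h$ on the
right of \eqref{eq:estimate}.

We first pass from $\Delta$ to $d^*d$. On $u_h$ we have $hD_t=-h\sqrt\Delta$,
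and any integer power of $hD_t$ acts as a smooth compactly supported Fourier
multiplier. Hence
$$
u_h=hD_tv_1+h\,dv_2,\qquad
v_1=h^2d^*d\,(hD_t)^{-3}u_h,\quad v_2=h\,d^*(hD_t)^{-2}u_h.
$$
Each $v=v_1,v_2$ satisfies $d^*v=0$, and so $\pa_t^2v+d^*dv=0$. For
$v'\in\Dom\Delta$ and a cutoff $\chi$ with $|d\chi|\leq C/h$, pairing
$\Delta v'$ with $\chi^2v'$ gives
$$
\|\chi h\,dv'\|+\|\chi h\,d^*v'\|\leq
C\|(v',h^2\Delta v')\|_{L^2(\supp\chi)}.
$$
The time multipliers above are uniformly bounded on $\langle t\rangle L^2$.
Applying the last inequality at most twice, we find
\begin{equation}\label{eq:tube}
\|\langle t\rangle^{-1}hD_tv\|_{L^2(\RR\times X_j(4\rho))}\leq C\mathcal M.
\end{equation}

Next we introduce the absorber. Let $W=h^{\ep/2-1}w_\rho$, and let $\tilde v$
solve
$$
\pa_t^2\tilde v+W\pa_t\tilde v+d^*d\tilde v=0,\qquad t\geq0,
$$
with the Cauchy data of $v$. The difference $e=v-\tilde v$ satisfies
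\begin{equation}\label{eq:energy}
\frac d{dt}\big(\|\pa_te\|^2+\|de\|^2\big)
=2\Re\langle W(\pa_tv-\pa_te),\pa_te\rangle
\leq\tfrac12\|W^{1/2}\pa_tv\|^2.
\end{equation}
Fix $T>\max I+2$. Since $W\leq C/h$, \eqref{eq:tube} and \eqref{eq:energy}
give
\begin{equation}\label{eq:compare}
\|u_h-hD_t\tilde v_1-h\,d\tilde v_2\|_{L^2([0,T]\times X)}
\leq Ch^{-1/2}\mathcal M.
\end{equation}

Fix $t_1>0$, small compared with $\min I$ and with the distance from the
support of $A$ to $\pa X$. Write the functions of $\sqrt\Delta$ as
superpositions of the operators $\cos(t'\sqrt\Delta)$. By finite propagation
speed, on $[0,3t_1]$ the form $v$ agrees up to a negligible error with the
corresponding solution on $M$. So on this interval it is negligible near
$\pa X$, and it is microlocalized on the geodesics issuing from $\WF'(A)$. By
\eqref{eq:energy} the same is true of $\tilde v$.

Let $\chi_T\in C_c^\infty((0,T))$ equal $1$ on $[t_1/2,T-1]$, and let
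$\tilde\Psi\in C_c^\infty((0,\infty))$ equal $1$ near $\supp\Psi$. By interior
ellipticity there is a compactly microlocalized semiclassical operator $B_h$,
with microsupport in $\WF'(B)$, such that on $I$, up to a negligible error,
$$
Bu_h=B_h\tilde\Psi(-hD_t)\chi_Tu_h.
$$
In view of \eqref{eq:compare}, it remains to show that
\begin{equation}\label{eq:last}
B_h(hD_t,\,hd)\,\tilde\Psi(-hD_t)\chi_T\tilde v
\quad\text{is negligible in }L^2(I\times X).
\end{equation}

Split $\tilde\Psi$ smoothly into $O(h^{-\ep/2})$ pieces, supported in
intervals of length $ch^{\ep/2}$. If \eqref{eq:last} fails, there are
sequences $h_\nu$, $f_\nu$ and pieces $\tilde\Psi_\nu$, centered at points
$\tau_\nu$, for which it fails with $\tilde\Psi_\nu$ in place of $\tilde\Psi$.
The kernel of $\tilde\Psi_\nu(-hD_t)$ is negligible off the diagonal, and $W$
is independent of $t$. Therefore
$$
u=\tilde\Psi_\nu(-hD_t)\chi_T\tilde v
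$$
is a damped wave on $J=(t_1,T-2)$, with semiclassical parameter
$h_\nu/\tau_\nu$. By Lemma~\ref{lem:detect} in the interior and a partition of
unity, its set $S$ meets $I\times\WF'(B)$. Theorem~\ref{thm:damped} gives a
$j$-geometric ray in $S$ which ends there. For $t_1<t<3t_1$ this ray lies on a
geodesic in $X^\circ$ issuing from $\WF'(A)$. Extending it along this geodesic
to $t=0$ contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
Square \eqref{eq:estimate}, with $N>n$, and sum over an orthonormal basis of
eigenforms $f$ of $M$. By \eqref{eq:HS}, the kernel of
$Be^{-it\sqrt\Delta}\Psi(h\sqrt\Delta)A$ has $L^2(I\times X\times X)$ norm
$O(h^{(j-1-n-j\ep)/2})$. By interior ellipticity it is localized, up to
negligible errors, at frequencies comparable to $h^{-1}$. Choose $\ep$ small
and sum over a dyadic partition of unity in $\sqrt\Delta$.
\end{proof}

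\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Psi$ generate a dyadic partition of unity, and let $h$ run through
$2^{-\mathbb N}$. Fix $a$ with $n-(j-1)+2s<a<n$. Choose $s'>s$ and $\ep>0$
such that $a>n-(j-1)+2s'+j\ep$. Let $k_h(t,z,o)$ be the kernel of
$e^{-it\sqrt\Delta}\Psi(h\sqrt\Delta)$, and put
$$
\mathcal M_h(o)^2=\int_\RR\int_{X_j(h^{1-\ep})}
\langle t\rangle^{-2}|k_h(t,z,o)|^2\,dz\,dt.
$$
Let $E$ be the Borel set of poles for which
$\sum_hh^{n-1-2s'}\mathcal M_h(o)^2=\infty$.

Let $\mu$ be a measure with compact support in $X^\circ$ which gives mass at
most $r^a$ to balls of radius $r$. Interior elliptic estimates give
$$
|v(o)|^2\leq Ch^{-n}\sum_{l=0}^n\int_{B(o,h)}|(h^2\Delta)^lv|^2.
$$
So $\int|v|^2\,d\mu\leq Ch^{a-n}\|v\|^2$ if $v$ is spectrally localized to
$h\sqrt\Delta\leq C$. Apply this to $k_h(t,z,\cdot)$ and use \eqref{eq:HS}:
$$
\int\mathcal M_h(o)^2\,d\mu(o)\leq Ch^{a-n}\,h^{j(1-\ep)-n}.
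$$
By our choice of $a$, the series defining $E$ is $\mu$-integrable, so
$\mu(E)=0$. By Frostman's lemma \cite[Theorem~8.8]{Mattila}, $E$ has Hausdorff
dimension at most $a$.

Let $o\notin E$. Suppose that $\alpha\in\Sigma$, over $X^\circ$, is not
reached at time $t_0>0$ by a $j$-geometric ray from $o$. By
Lemma~\ref{lem:compact} and Proposition~\ref{prop:closed}, the hypothesis of
Theorem~\ref{thm:estimate} holds with $A$ a cutoff function equal to $1$ near
$o$, with $B$ elliptic at $\alpha$, and with $I$ a neighborhood of $t_0$.
Taking $f=\delta_o$ gives
$$
\|Be^{-it\sqrt\Delta}\Psi(h\sqrt\Delta)\delta_o\|_{L^2(I\times X)}
\leq Ch^{s'-n/2}.
$$
Summing over $h$, we see that $e^{-it\sqrt\Delta}\delta_o$ is microlocally
$H^{s-n/2}$ at the characteristic covector with $\tau<0$ corresponding to
$(t_0,\alpha)$. In $\tau<0$ this distribution agrees microlocally with
$2\pa_tu_o$, and $\pa_t$ is elliptic there. So $u_o$ is $H^{1-n/2+s}$ at this
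covector. The case $\tau>0$ follows by complex conjugation, and $u_o$ has no
wave front set off the characteristic set.

Thus the poles for which the conclusion fails lie in $E$. Letting $a$ decrease
to $n-(j-1)+2s$ gives the dimension bound. The last assertion follows by
taking a sequence of values of $s$ increasing to $(j-1)/2$.
\end{proof}

\end{document}
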